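\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\h}{\hbar}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\am}{\mathsf a}
\newcommand{\PDO}{\Psi DO}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Damped wave equation]{Improved spectral deviation bounds for the damped wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

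\begin{document}
\begin{abstract}
We bound the number of eigenvalues of the damped wave equation whose imaginary part deviates from the mean damping, on any compact manifold with Anosov geodesic flow. For every deviation, the exponent is strictly smaller than the large deviation exponent obtained by Anantharaman in constant curvature and on surfaces. We also prove a polynomial lower bound near a totally geodesic hypersurface. It shows that the expected extension of her theorem to variable curvature is false in dimension at least three, and that our exponent is attained on these examples in the limit of strong damping.
\end{abstract}
\maketitle

\section{Results on the spectrum of the damped wave equation}
Let $(M,g)$ be a compact connected Riemannian manifold of dimension $d\ge2$, without boundary, and let $a\in C^\infty(M,\R)$. The function $e^{it\tau}u(x)$ solves $(\partial_t^2-\Delta+2a\partial_t)v=0$ exactly when
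\[(-\Delta-\tau^2+2ia\tau)u=0.\]
The possible values of $\tau$ form a discrete set in a horizontal strip. We ask how many of them have an imaginary part far from the mean of $a$.

\subsection{Semiclassical formulation}
We use the setting of \cite{Sj00,An10}. Let $P=-\h^2\Delta/2$. Let $Q(z)\in\PDO^1$ be holomorphic for $z$ near $\frac12$ and formally self-adjoint for real $z$. Denote by $q$ the principal symbol of $Q(\frac12)$, and by $\Sigma$ the set of $z$ near $\frac12$ for which $P+i\h Q(z)-z$ is not invertible. The equation above corresponds to $z=\h^2\tau^2/2$ and $Q(z)=a\sqrt{2z}$. Fix $c>0$ and, counting multiplicities, set
\[N(\alpha)=\sharp\{z\in\Sigma,\ |\Re z-\tfrac12|\le c\h,\ \Im z\ge\alpha\h\}.\]
All these $z$ satisfy $\Im z=O(\h)$ \cite{Sj00}. Taking adjoints changes $q$ into $-q$ and $z$ into $\bar z$, so it is enough to study deviations upwards.

We assume that the geodesic flow $G^t$ on $S^*M$ is Anosov, as it is in negative curvature. Let $\cM$ be the set of its invariant probability measures, $L$ the Liouville measure and $\varphi$ the infinitesimal unstable Jacobian. Write $f(\mu)=\int f\,d\mu$, $\bar q=q(L)$, $q^+=\max_{\cM}q(\mu)$, and
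\[I(\mu)=\varphi(\mu)-h_{KS}(\mu),\qquad \chi(\mu)=\lim_{t\to+\infty}\frac1t\int\log\|dG^t\|\,d\mu .\]
Thus $\chi(\mu)$ is the mean of the largest Lyapunov exponent.

\subsection{Background}
For $\alpha>\bar q$, Sj\"ostrand \cite{Sj00} proved that $N(\alpha)=o(\h^{1-d})$. Anantharaman \cite{An10} proved that $N(\alpha)\le\h^{-H(\alpha)-o(1)}$, where
\begin{equation}\label{e:old}
H(\alpha)=(d-1)\sup\Big\{\frac{h_{KS}(\mu)}{\varphi(\mu)},\ q(\mu)=\alpha\Big\},
\end{equation}
when the curvature is $-1$ and when $M$ is a negatively curved surface. She expected the same bound in variable curvature in all dimensions. In her two cases $\varphi(\mu)=(d-1)\chi(\mu)$, so that $H(\alpha)$ equals
\begin{equation}\label{e:old2}
d-1-\inf\{I(\mu)/\chi(\mu),\ q(\mu)=\alpha\}.
\end{equation}
On a general Anosov manifold, the known exponent is the weaker one in which $\chi(\mu)$ is replaced by the maximal expansion rate \cite{No11}. Gong \cite{Go24} treated deviations that shrink logarithmically.

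Strips without eigenvalues were found by Schenck \cite{Sc10} under a pressure condition, by Nonnenmacher \cite{No11} when the least damped set has small entropy, and on surfaces in \cite{Ji20,DJN22}. The lower bounds of \cite{An10,GJ25} are sublinear in the frequency, so they do not give a power of $\h^{-1}$ in one window.

\subsection{Results}
\begin{thm}\label{t:upper}
Assume that the geodesic flow is Anosov, and let $\bar q<\alpha\le q^+$. Define
\[\cH(\alpha)=d-1-\min_{\mu\in\cM,\ q(\mu)\ge\alpha}\ \frac{I(\mu)+\big(I(\mu)-2(q(\mu)-\alpha)\big)_+}{\chi(\mu)} .\]
Then, for every $c>0$,
\[\limsup_{\h\to0}\frac{\log N(\alpha)}{|\log\h|}\le\cH(\alpha).\]
Moreover, $\cH(\alpha)$ is strictly smaller than \eqref{e:old2}.
\end{thm}

Let $\Pr(f)=\sup_\mu(h_{KS}(\mu)+f(\mu))$ be the pressure.

\begin{coro}\label{c:const}
Assume that the curvature is $-1$. For $\bar q<\alpha\le q^+$,
\[\cH(\alpha)=\max_{s\ge\alpha}\ \min\{H(s),\ 2H(s)-(d-1)+2(s-\alpha)\}<H(\alpha).\]
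If $\alpha\ge s_1$, where $s_1$ maximizes $H(s)+s$, then $\cH(\alpha)=2H(\alpha)-(d-1)$. Furthermore, $N(\alpha)=0$ for small $\h$ as soon as
\[\alpha>\inf_{\beta\ge1}\frac{\Pr(\beta q)-\frac{d-1}2}{\beta}.\]
\end{coro}
\begin{proof}
Here $\chi=1$ and $I=d-1-h_{KS}$, which gives the formula. The second claim holds because the concave function $H(s)+s$ decreases for $s\ge s_1$. Finally, $H(s)+s-\alpha\le\Pr(\beta q)-\beta\alpha$ for $s\ge\alpha$ and $\beta\ge1$, so the last condition makes $\cH(\alpha)$ negative.
\end{proof}
For $\alpha\ge s_1$, the saving over the Weyl exponent $d-1$ is therefore doubled. The value $\beta=1$ gives the gap of \cite{Sc10}. Letting $\beta\to\infty$ gives a gap below $q^+$ when $H(q^+)<\frac{d-1}2$, as in \cite{No11}.

One may ask whether $\chi(\mu)$ can be replaced by the average exponent $\varphi(\mu)/(d-1)$, as \eqref{e:old} suggests. It cannot. Let $(M,g_0)$ be a compact hyperbolic manifold containing a connected, embedded, two-sided, totally geodesic hypersurface $Y$. Such manifolds exist in all dimensions \cite{Mi76}. Let $a\in C^\infty(M)$ vanish on $Y$ and be positive elsewhere.

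\begin{thm}\label{t:lower}
Let $d\ge3$ and $c\ge2$. There are a smooth family of negatively curved metrics $g_\eps$, $0\le\eps<\eps_1$, starting at $g_0$, and a residual set of $\eps\in\,]0,\eps_1[$, for which the following holds. Put $\ell=\sqrt{(1+2\eps)(1-\eps)}>1$. Take the metric $g_\eps$ and $Q=q=-na$, where $n\ge1$ is an integer.
\begin{enumerate}
\item[(i)] For every $n$ and every $\alpha<-\ell/2$, we have $\limsup_{\h\to0}\h^{d-2}N(\alpha)>0$.
\item[(ii)] For fixed $\alpha<0$, we have $\alpha>\bar q$ when $n$ is large, and
\[\lim_{n\to\infty}\cH(\alpha)=d-2-\Big(1+\frac{2\alpha}\ell\Big)_+,\qquad
\limsup_{n\to\infty}H(\alpha)\le\frac{(d-1)(d-2)}{d-2+\ell}<d-2 .\]
\end{enumerate}
\end{thm}
So the bound with exponent \eqref{e:old} fails for metrics arbitrarily close to a hyperbolic one. On the other hand, $\cH(\alpha)$ is sharp in the limit $n\to\infty$ for all $\alpha<-\ell/2$. The threshold $-\ell/2$ also shows that the coefficient $2$ in the definition of $\cH$ cannot be lowered.

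\begin{rem}
We do not prove that $\cH(\alpha)$ is optimal for a fixed damping, and we have no lower bound in constant curvature. Theorem \ref{t:upper} does not contain the gaps of \cite{Ji20,DJN22}, nor that of \cite{Sc10} when the Lyapunov exponents are unequal.
\end{rem}

\begin{rem}
Averaging and Jensen's inequality are used as in \cite{Sj00,An10}. The gain comes from using the past and the future simultaneously, each up to the Ehrenfest time, in a Hilbert--Schmidt norm. This is Dyatlov's idea \cite{Dy19} for resonances of convex cocompact manifolds, which followed work of Naud \cite{Na14}; see also \cite{Cu26}. Here there is no trapped set on which to localize. We split the accumulated damping into two equal factors, as in the Aluthge transform, and use Schatten norms of all orders. Section \ref{s:HS} uses long-time WKB constructions in the manner of \cite{Be77,AN07}. The use of subharmonicity in a complex parameter to get generic lower bounds, in Section \ref{s:lower}, is due to Christiansen \cite{Ch05} in potential scattering.
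\end{rem}

\section{Entropy and time changes}\label{s:dyn}
The set $\cM$ is compact and convex. The functions $I$ and $-\chi$ are affine, bounded and lower semicontinuous on it. Moreover $\inf\chi>0$, $I\ge0$, and $I$ vanishes only at $L$ \cite{BR75}.

It follows that the minimum defining $\cH(\alpha)$ is attained, at some $\mu$ with $I(\mu)>0$. If $q(\mu)=\alpha$, this minimum is $2I(\mu)/\chi(\mu)$. If $q(\mu)>\alpha$, the convex combination $\nu$ of $\mu$ and $L$ with $q(\nu)=\alpha$ satisfies $I(\nu)/\chi(\nu)<I(\mu)/\chi(\mu)$. In both cases the last assertion of Theorem \ref{t:upper} follows.

From now on, fix $0<J<d-1-\cH(\alpha)$. For $\beta>0$, put
\[\kappa=\frac2{2-\min(\beta,1)} .\]

\begin{lem}\label{l:dual}
There are $\beta>0$, $\alpha'<\alpha$, $\lambda_0<1$ and a smooth function $\lambda>0$ on $S^*M$ such that
\begin{align}
I(\mu)-\beta(q(\mu)-\alpha')&\ge (J/\kappa)\,\lambda(\mu)&&(\mu\in\cM),\label{e:dual}\\
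\log\|dG^t_\rho\|&\le\lambda_0\int_0^t\lambda(G^s\rho)\,ds+C&&(t\ge0).\label{e:growth}
\end{align}
\end{lem}
\begin{proof}
At each $\mu$, at least one of the affine lower semicontinuous functions
\[\alpha-q(\mu),\qquad I(\mu)-J\chi(\mu),\qquad I(\mu)-(q(\mu)-\alpha)-\tfrac J2\chi(\mu)\]
is positive. By the minimax theorem, some convex combination of them has a positive minimum. We may take its coefficients $\theta_1,\theta_2,\theta_3$ positive, and then rescale them so that $\theta_2+\theta_3=1$. With $\beta=\theta_1+\theta_3$ we have $\theta_3\le\min(\beta,1)$, hence
\[I(\mu)-\beta(q(\mu)-\alpha)>J(1-\theta_3/2)\chi(\mu)\ge(J/\kappa)\chi(\mu).\]
Let $f_j=2^{-j}\log\|dG^{2^j}\|\ge0$. Then $f_j(\mu)$ decreases to $\chi(\mu)$. The compact sets where $I(\mu)-\beta(q(\mu)-\alpha)\le(J/\kappa)f_j(\mu)$ decrease to the empty set, so one of them is empty. For this $j$, take $\lambda>f_j$ smooth and close to $f_j$, and $\alpha'$ close to $\alpha$. This gives \eqref{e:dual}.

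Finally, cut $[0,t]$ at the points of $s+2^j\mathbb Z$, use submultiplicativity, and average over $s$. This gives $\log\|dG^t_\rho\|\le\int_0^tf_j(G^s\rho)ds+C$, hence \eqref{e:growth}.
\end{proof}

Let $\Phi^t$ be the flow obtained by dividing the generator of $G^t$ by $\lambda$. Thus $\Phi^t\rho=G^\tau\rho$, where $\int_0^\tau\lambda(G^s\rho)ds=t$. Differentiating and using \eqref{e:growth}, we get
\begin{equation}\label{e:Phi}\|d\Phi^t\|\le C(1+|t|)e^{\lambda_0|t|}.\end{equation}
Negative times are covered because $dG^t$ is symplectic transversally to the flow.

For an Anosov flow and a smooth function $f$, the exponential growth rate of $\int\exp(\int_0^tf\circ\Phi^s\,ds)\,dL$ is the pressure of $f$ minus the unstable Jacobian \cite{Ki90}. By Abramov's formula, this gives, for every $y\in\R$,
\begin{equation}\label{e:Kifer}
\lim_{t\to\infty}\frac1t\log\int\exp\Big(\beta\int_0^t\frac{q-y}\lambda\circ\Phi^sds\Big)dL
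=\Lambda(y):=\sup_{\mu\in\cM}\frac{\beta(q(\mu)-y)-I(\mu)}{\lambda(\mu)} .
\end{equation}
We have $\kappa\Lambda(\alpha')\le-J$, and $\Lambda(y)\to-\infty$ as $y\to+\infty$.

\section{Averaging}\label{s:ave}
Put $T=|\log\h|$ and fix $0<\eta<1/8$. We write $z=\frac12+\h\zeta$, with $\zeta$ in a fixed compact set. All estimates are uniform in $\zeta$.

\subsection{Quantizing the time change}
Extend $\lambda$ to a positive function on $T^*M$, equal to $\langle\xi\rangle^2$ at infinity. Let $A_0\in\PDO^{-1}$ be a self-adjoint quantization of $\lambda^{-1/2}$. The operator $P_0=A_0(P-\frac12)A_0$ is bounded. Its principal symbol $p_0$ vanishes exactly on $S^*M$, and generates $\Phi^t$ there.

By \eqref{e:Phi}, submultiplicativity and continuity, the differential of the Hamiltonian flow of $p_0$ grows at an exponential rate less than $1$ on some compact set $\{|p_0|\le e_0\}$. Choose a smooth $f$ with $f(x)=x$ near $0$, $0\le f'\le1$ and $\operatorname{supp}f'\subset\,]-e_0,e_0[$. Set
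\[A=A_0\,(f(P_0)/P_0)^{1/2},\qquad \tilde P=A^*(P-\tfrac12)A=f(P_0).\]
Then $A\in\PDO^{-1}$ is elliptic, and $\tilde P$ is a constant plus a compactly microlocalized operator. The flow of $\tilde P$ extends $\Phi^t$, and its expansion rate is less than $1$ on all of $T^*M$. Write
\[X=\tilde P/\h,\qquad U(t)=e^{-itX},\qquad R(t)=U(-t)RU(t).\]
By Egorov's theorem (Section \ref{s:symbols}), there is $\delta<\frac12$ such that, for $R$ bounded in $\PDO^0$ and $|t|\le T/2$, the operators $R(t)$ are bounded in $\PDO^0_\delta$.

We have $A^*(P+i\h Q(z)-z)A=i\h\cL(\zeta)$, where
\[\cL(\zeta)=-iX+B_\zeta,\qquad B_\zeta=A^*(Q(z)+i\zeta)A\in\PDO^0 .\]
So we must count the points where the Fredholm family $\cL(\zeta)$ of bounded operators is not invertible. On $S^*M$, the symbol of $B_\zeta$ is $(q+i\zeta)/\lambda+O(\h)$.

\subsection{Factorization of the propagator}
\begin{lem}\label{l:conj}
If $\Gamma/T$ and $R$ are bounded in $\PDO_\delta^0$, then $\|e^{\Gamma}Re^{-\Gamma}-R\|\le CT\h^{1-2\delta}$.
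\end{lem}
\begin{proof}
We have $\|\ad_\Gamma^mR\|\le C_m(T\h^{1-2\delta})^m$. Expand $e^{s\Gamma}Re^{-s\Gamma}$ in $s$ to order $m$. The remainder is at most $e^{2\|\Gamma\|}\|\ad_\Gamma^mR\|$, and $e^{2\|\Gamma\|}\le\h^{-C}$. Take $m$ large.
\end{proof}

By a \emph{kick} we mean multiplication by a function of modulus one, taken from a fixed finite subset of $C^\infty(M)$.

\begin{lem}\label{l:fact}
Let $B$ be bounded in $\PDO^0$. Put $B'=(B+B^*)/2$ and $\Gamma=\int_{-T/2}^{T/2}B'(t)\,dt$. Let $W$ be the evolution generated by $-iX+B$ during a time $T$, interrupted by $O(T)$ kicks. For $0\le\sigma\le1$ and small $\h$,
\[W=U(T/2)\,e^{(1-\sigma)\Gamma}Z\,e^{\sigma\Gamma}\,U(T/2),\qquad\text{with }\|Z^{\pm1}\|\le2 .\]
\end{lem}
\begin{proof}
Write the evolution from time $-T/2$ to time $t$ as $U(t)W_tU(T/2)$. Then $\partial_tW_t=B(t)W_t$, and a kick $m$ at time $t$ multiplies $W_t$ by the unitary operator $m(t)$. Put
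\[\Gamma_t=\sigma\Gamma-\int_{-T/2}^tB'(s)\,ds,\qquad Z_t=e^{\Gamma_t}W_te^{-\sigma\Gamma},\]
so that $Z_{-T/2}=1$. We have $(\partial_te^{\Gamma_t})e^{-\Gamma_t}=-\int_0^1e^{s\Gamma_t}B'(t)e^{-s\Gamma_t}ds$. By Lemma \ref{l:conj},
\[\partial_tZ_t=\big(B(t)-B'(t)+O(T\h^{1-2\delta})\big)Z_t ,\]
and $B-B'$ is skew-adjoint. At a kick, $Z_t$ is multiplied by $m(t)+O(T\h^{1-2\delta})$. Hence $\|Z_t^{\pm1}\|\le\exp(CT^2\h^{1-2\delta})$. Take $Z=Z_{T/2}$.
\end{proof}

\subsection{Energy localization}
For fixed integers $k\ge1$, let $\Pi_k$ be the spectral projector of $X$ on $[-k\h^{-\eta},k\h^{-\eta}]$. Call $R$ \emph{tame} if $\|\ad_X^mR\|\le C_m\h^{-C}T^{2m}$ for all $m\ge0$, with $C$ independent of $m$.

Finite products of tame operators are tame. The map $\ad_X$ preserves bounded subsets of $\PDO^0$ and commutes with $R\mapsto R(t)$. So, by the Duhamel and Leibniz formulas, the evolutions of Lemma \ref{l:fact} and their inverses are tame. So is $e^{w\Gamma}$ when $\Re w=O(1)$ and $\Im w=O(T)$.

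\begin{lem}\label{l:energy}
(i) If $R$ is tame, then $(1-\Pi_{k+1})R\Pi_k$ and $\Pi_kR(1-\Pi_{k+1})$ are $O(\h^\infty)$.

(ii) Let $\Pi^\Delta$ be the spectral projector on $|\sqrt{-\Delta}-\h^{-1}|\le\h^{-2\eta}$. Then $(1-\Pi^\Delta)\Pi_k=O(\h^\infty)$. In particular, $\Pi_k$ has rank $O(\h^{-d})$.
\end{lem}
\begin{proof}
(i) Let $\hat\varrho\in C_c^\infty(]-1,1[)$ equal $1$ near $0$, and put $R_1=\int\varrho(s)R(\h^\eta s)\,ds$. The operator $R_1$ does not connect spectral values of $X$ at distance $\h^{-\eta}$ or more. By Taylor's formula, $R-R_1=O(\h^{-C}(\h^\eta T^2)^m)$ for every $m$.

(ii) Put $X_0=(P-\frac12)/\h=(A^*)^{-1}XA^{-1}$. Commuting, we get $X_0^m=\sum_{j\le m}E_jX^j$ with $E_j\in\PDO^{2m}$. Also $\Pi_k=\psi(\tilde P)\Pi_k$ for a cutoff $\psi$ near $0$, and $\psi(\tilde P)$ is compactly microlocalized. Hence $\|X_0^m\Pi_k\|=O(\h^{-\eta m})$. On the range of $1-\Pi^\Delta$ we have $|X_0|\ge\h^{-2\eta}/2$.
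\end{proof}

Let $\|\cdot\|_p$ denote the Schatten norm, or quasi-norm, of order $p>0$. An operator of rank $O(\h^{-d})$ and norm $O(\h^\infty)$ is negligible for each of them. We use this fact without further mention.

\section{A Hilbert--Schmidt estimate beyond the Ehrenfest time}\label{s:HS}
By Lemma \ref{l:fact}, kicks cost only a bounded factor. We now use random kicks to remove the interference between different geodesics.

Let $i_0$ be the injectivity radius of $M$. Choose finitely many real smooth functions $\psi_l$, with supports of diameter less than $i_0/2$, such that the sets $\{\psi_l=1\}$ cover $M$. Put $m=\exp(i\pi\sum_l\theta_l\psi_l)$, where the $\theta_l$ are independent and uniform in $\{0,1\}$. If $d(x,x')>i_0/2$, some $\psi_l$ equals $1$ at $x$ and $0$ at $x'$, so $\mathbb E\,m(x)\overline{m(x')}=0$. Differentiating,
\begin{equation}\label{e:decor}
\mathbb E\big[\nabla^\nu m(x)\otimes\overline{\nabla^{\nu'}m(x')}\big]=0\qquad\text{if }d(x,x')>i_0/2 .
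\end{equation}
Let $t_*=i_0\min\lambda/8$ and $t_j=jT/\lceil T/t_*\rceil$. Let $W(t)$ be the evolution generated by $-iX+B$, with independent copies $m_j$ of $m$ applied at the times $t_j$, $j\ge1$.

\begin{prop}\label{p:HS}
Let $B$ be bounded in $\PDO^0$, with symbol $b+O(\h)$ on $S^*M$, where $b$ is real. For $t\in\{T,2T\}$,
\[\mathbb E\,\|W(t)\Pi_k\|_2^2\le\h^{1-d-3\eta}\int\exp\Big(2\int_0^tb\circ\Phi^s\,ds\Big)dL+O(\h^\infty).\]
\end{prop}
\begin{proof}
\emph{Reduction to spherical waves.} We use the following parametrix \cite[\S5.1]{So93}. There are $0<r_0<r_1<i_0/8$ and $\varrho\in\mathcal S(\R)$, with $|\varrho|\ge\frac12$ on $[-1,1]$, such that $\varrho(\sqrt{-\Delta}-\tau)$ has kernel
\[\tau^{(d-1)/2}\am_\tau(x,y)e^{i\tau d(x,y)}+O(\tau^{-\infty}).\]
Here $\am_\tau$ is bounded in $C^\infty$ and supported in $r_0\le d(x,y)\le r_1$.

By Lemma \ref{l:energy}(ii), it suffices to bound the sum of $\mathbb E\|W(t)\varrho(\sqrt{-\Delta}-\tau)\|_2^2$ over $\tau=\h^{-1}+l$, for integers $|l|\le\h^{-2\eta}$. Fix $l$ and $y$. Lift $y$ to the universal cover $\tilde M$, and put $r=d(\cdot,y)$. For an amplitude $\am$ on $\tilde M$, let $[\am]$ be the function on $M$ obtained by summing $\am e^{ir/\h}$ over deck transformations. The kernel above, as a function of $x$, is $\h^{(1-d)/2}[\am^{in}]+O(\h^\infty)$. The amplitude $\am^{in}$ is supported in the annulus $D_y=\{r_0\le r\le r_1\}$, and $\nabla^\nu\am^{in}=O(\h^{-2\eta\nu})$.

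\emph{Geometry.} An Anosov manifold has no conjugate points \cite{Kl74}. Its normal Jacobi fields with $\mathsf J(0)=0$ satisfy $|\mathsf J'(s)|\le C|\mathsf J(s)|$ and $|\mathsf J(s)|\le C|\mathsf J(s')|$ for $r_0\le s\le s'$ \cite{Eb73}. (In negative curvature these facts are elementary.) So, in $\{r\ge r_0\}$, the Hessian of $r$ is bounded, and so is the differential of the backward flow of $\nabla r$.

Differentiate $|\nabla r|^2=1$ a number $\nu\ge3$ of times. This expresses the Lie derivative of $\nabla^\nu r$ along $\nabla r$ as a polynomial in lower derivatives of $r$ and in derivatives of the curvature. Integrating from $\{r=r_0\}$, we find by induction that each $\nabla^\nu r$ is bounded by a power of $T$ on $\{r_0\le r\le CT\}$.

Let $\Theta^s$ be the flow of $V=\nabla r/\lambda(x,dr)$. It is the projection of $\Phi^s$ restricted to the graph of $dr$. Since it is a time change of the flow of $\nabla r$, we have $\|d\Theta^{-s}\|\le C(1+s)$ for $s\ge0$, as long as the trajectory stays in $\{r\ge r_0\}$. By variation of constants, each higher derivative of $\Theta^{-s}$ is then bounded by a power of $T$, on the same region and for $s\le2T$.

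\emph{Transport equations.} For $\am$ supported in $\{r_0\le r\le CT\}$, stationary phase and a partition of unity give, for every $K$,
\[(-iX+B)[\am]=\Big[\sum_{j<K}\h^jL_j\am\Big]+O_{L^2}\big(\h^{K-C}\|\am\|_{C^{2K+C}}\big),\]
with $C$ independent of $K$. Here $L_j$ is a differential operator of order at most $j+1$. Each derivative of its coefficients is bounded by a power of $T$. Since $\tilde P$ is self-adjoint and its principal symbol vanishes on $S^*M$,
\[L_0=-V-\tfrac12\dv V+b(x,dr)+ic_0,\qquad c_0\text{ real}.\]
Let $S(t,s)$ be the solution operator of $\partial_t-L_0$, kicks included. It composes with $\Theta^{s-t}$, multiplies by the exponential of the integral of $b-\frac12\dv V+ic_0$ along the trajectory, and multiplies by $m_j(\Theta^{t_j-t}x)$ for each $t_j\in\,]s,t]$. Set
\[\am_0(t)=S(t,0)\am^{in},\qquad \am_j(t)=\int_0^tS(t,s)\sum_{i=1}^jL_i\am_{j-i}(s)\,ds,\qquad \am=\sum_{j<K}\h^j\am_j .\]
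These amplitudes are supported in $\Theta^tD_y$. By the chain rule and induction on $j$,
\begin{equation}\label{e:amp}
|\nabla^\nu\am_j(t,x)|\le T^{C_{\nu,j}}\h^{-2\eta(\nu+2j)}\exp\int_0^t(b-\tfrac12\dv V)(\Theta^{-s}x)\,ds .
\end{equation}
The exponential, the volume of the support and the norm of the evolution are all at most $\h^{-C}$. Duhamel's formula therefore gives
\[W(t)[\am^{in}]=[\am(t)]+O_{L^2}(\h^{K(1-4\eta)-C}).\]

\emph{Averaging over the kicks.} Let $x\ne x'$ in $\Theta^tD_y$ project to the same point of $M$. The distance in $\tilde M$ between $\Theta^{s-t}x$ and $\Theta^{s-t}x'$ is at most $i_0/4$ at $s=0$, and at least $2i_0$ at $s=t$. It changes by at most $i_0/4$ between consecutive times $t_j$. So, at some $t_j$, it lies in $]i_0/2,3i_0/4]$, and it then equals the distance in $M$.

By construction, $\am(t,x)$ depends on $m_j$ only through a finite jet of $m_j$ at $\Theta^{t_j-t}x$, and this dependence is linear. By independence and \eqref{e:decor}, $\mathbb E\,\am(t,x)\overline{\am(t,x')}=0$. Using \eqref{e:amp} and the change of variables $\Theta^t$, we get
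\[\mathbb E\|[\am(t)]\|^2=\mathbb E\int_{\tilde M}|\am(t)|^2\le T^{C_K}\int_{D_y}\exp\Big(2\int_0^tb\circ\Phi^s(x,dr)\,ds\Big)dx .\]
The image of $dx\,dy$ under $(x,y)\mapsto(x,dr)$ is at most a constant times $L$. Multiply by $\h^{1-d}$, integrate in $y$, and sum over the $O(\h^{-2\eta})$ values of $l$. As $K$ is arbitrary, the proposition follows.
\end{proof}

From now on, $B'$ and $\Gamma$ are those associated with $B_\zeta$ in Lemma \ref{l:fact}, and
\[\cY_w=e^{w\Gamma}U(T)e^{w\Gamma}.\]

\begin{coro}\label{c:HS}
Fix $y\in\R$. For $\Im\zeta\ge y$ and small $\h$,
\[\|e^{\beta\Gamma/2}\Pi_k\|_2^2\le\h^{1-d-\Lambda(y)-4\eta},\qquad \|\cY_{\beta/2}\Pi_k\|_2^2\le\h^{1-d-2\Lambda(y)-4\eta}.\]
\end{coro}
\begin{proof}
Take $B=\beta B'/2$, so that $2b\le\beta(q-y)/\lambda$. Lemma \ref{l:fact} with $\sigma=1$ gives $\|e^{\beta\Gamma/2}\Pi_k\|_2\le2\|W(T)\Pi_k\|_2$.

Next, apply that lemma with $\sigma=0$ on $[0,T]$ and with $\sigma=1$ on $[T,2T]$. This gives
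\[W(2T)=U(T/2)\,Z_2\,\cY_{\beta/2}\,Z_1\,U(T/2),\qquad\|Z_i^{\pm1}\|\le2 .\]
The operator $Z_1^{-1}$ is a product of tame operators. Hence
\[\|\cY_{\beta/2}\Pi_k\|_2\le4\|W(2T)\Pi_{k+1}\|_2+O(\h^\infty).\]
Both inequalities hold for every choice of kicks. Conclude by Proposition \ref{p:HS} and \eqref{e:Kifer}.
\end{proof}

\section{Schatten norms and Jensen's inequality}\label{s:Jensen}
Put $p=\kappa\beta$.

\begin{prop}\label{p:Sp}
For $\Im\zeta\ge y$, we have $\|\Pi_2\cY_{1/2}\|_p^p\le C\h^{1-d-\kappa\Lambda(y)-4\eta}$.
\end{prop}
\begin{proof}
Suppose first that $\beta<1$. Put $\gamma=(1-\beta)/2$ and $p'=\beta/\gamma$, so that $1/p=1/2+2/p'$. By Lemma \ref{l:energy},
\[\Pi_2\cY_{1/2}=(\Pi_2e^{\gamma\Gamma})(\cY_{\beta/2}\Pi_3)(\Pi_3e^{\gamma\Gamma})+O(\h^\infty).\]
To estimate the outer factors, let $\Gamma'$ be the compression of $\Gamma$ to the range of $\Pi_{k+1}$. Since $(1-\Pi_{k+1})e^{s\Gamma}\Pi_k=O(\h^\infty)$ for $0\le s\le\gamma$, Duhamel's formula gives $e^{\gamma\Gamma}\Pi_k=e^{\gamma\Gamma'}\Pi_k+O(\h^\infty)$. Convexity of the exponential, applied in an eigenbasis of $\Gamma'$, gives
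\[\|e^{\gamma\Gamma'}\|_{p'}^{p'}=\Tr e^{\beta\Gamma'}\le\Tr(\Pi_{k+1}e^{\beta\Gamma}\Pi_{k+1})=\|e^{\beta\Gamma/2}\Pi_{k+1}\|_2^2 .\]
Now use H\"older's inequality, which holds for all positive Schatten orders, and Corollary \ref{c:HS}. The coefficient of $-\Lambda(y)$ in the resulting exponent is $p(1+2/p')=p/\beta=\kappa$.

Suppose now that $\beta\ge1$, so that $\kappa=2$ and $p=2\beta$. Consider $F(w)=e^{w^2}\Pi_2\cY_{\beta w/2}$ on the strip $0\le\Re w\le1$. On $\Re w=0$, its operator norm is at most $1$. On $\Re w=1$,
\[\|F(w)\|_2\le e\,\|\cY_{\beta/2}\Pi_3\|_2+O(\h^\infty).\]
This follows from tameness when $|\Im w|\le T$, and from the Gaussian factor otherwise. Complex interpolation between the operator norm and the Hilbert--Schmidt norm, at $w=1/\beta$, gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:upper}]
Choose $\psi\in C_c^\infty(]0,1[)$ of integral one, and set
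\[K(\zeta)=\int\psi(t)\,e^{(T+t)\cL(\zeta)}\,dt .\]
Then $1-K$ is the product of $\cL$ and a bounded holomorphic family that commutes with $\cL$.

Integration by parts gives $\|K\cL^m\|\le C_m\h^{-C}$, with $C$ independent of $m$. Since $X=i(\cL-B_\zeta)$, the power $X^m$ is a polynomial in $\cL$ with bounded operator coefficients, which may be placed on either side. Hence $K(1-\Pi_1)$ and $(1-\Pi_1)K$ are $O(\h^\infty)$. We can thus write
\[1-K=\big(1-K(1-\Pi_1)\big)(1-\tilde K),\qquad \tilde K=\big(1-K(1-\Pi_1)\big)^{-1}K\Pi_1 .\]
The family $\tilde K=K+O(\h^\infty)$ is holomorphic and has rank $O(\h^{-d})$. Multiplicities add under products of holomorphic Fredholm families \cite{GS71}. So the points we want to count are, with multiplicity, among the zeros of $\det(1-\tilde K)$.

We now conjugate by $S=e^{\Gamma/2}U(T/2)$. The commutator $[X,\Gamma]=-i(B'(T/2)-B'(-T/2))$ is bounded in $\PDO^0_\delta$. By Lemma \ref{l:conj},
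\[S\cL S^{-1}=e^{\Gamma/2}\big(-iX+B_\zeta(-T/2)\big)e^{-\Gamma/2}=-iX+O(1).\]
Therefore $Se^{t\cL}S^{-1}=O(1)$ for $0\le t\le1$. Lemma \ref{l:fact}, with $\sigma=\frac12$ and no kicks, gives $SKS^{-1}=\cY_{1/2}Z'$ with $\|Z'\|\le C$. Since $S$ is tame,
\[S\tilde KS^{-1}=\Pi_2\cY_{1/2}Z'+O(\h^\infty).\]
Let $k_j(\zeta)$ be the eigenvalues of $\tilde K(\zeta)$. Weyl's inequality and Proposition \ref{p:Sp} give
\begin{equation}\label{e:eig}
\sum_j|k_j(\zeta)|^p\le C\h^{1-d-\kappa\Lambda(y)-4\eta}\qquad(\Im\zeta\ge y).
\end{equation}

Fix an integer $m\ge p$. The holomorphic function $\det(1-\tilde K^m)$ is divisible by $\det(1-\tilde K)$. Choose $y_0>\alpha$ so large that all the points counted by $N(\alpha)$ have $\Im\zeta\le y_0$, and that \eqref{e:eig} is $O(\h)$ for $y=y_0$. Then $\log|\det(1-\tilde K(iy_0)^m)|=O(\h)$.

On the rectangle $|\Re\zeta|\le c+1$, $\alpha'\le\Im\zeta\le y_0+1$, we use $\log(1+x^m)\le Cx^p$ and $\kappa\Lambda(\alpha')\le-J$. They give
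\[\log|\det(1-\tilde K^m)|\le C\h^{1-d+J-4\eta}.\]
Jensen's inequality now yields $N(\alpha)\le C(\h^{1-d+J-4\eta}+\h)$. As $N(\alpha)$ is an integer, the last term can be dropped. Let $\eta\to0$ and $J\to d-1-\cH(\alpha)$.
\end{proof}

\section{A lower bound near a totally geodesic hypersurface}\label{s:lower}
We prove Theorem \ref{t:lower}. In a collar $\{|r|<r_0\}$ of $Y$, the dual metric of $g_0$ is $\xi_r^2+\cosh^{-2}r\,|\xi_Y|^2$. Choose a smooth quadratic form $\mathsf k$ on $T^*M$, positive definite away from $Y$, and equal to $2\xi_r^2+r^2|\xi_Y|^2$ in the collar (which we shrink if needed). Define
\[g_\eps^{-1}=g_0^{-1}+\eps\,\mathsf k,\qquad \ell_\eps=\sqrt{(1+2\eps)(1-\eps)},\qquad |\eps|\le2\eps_1 .\]
We take $\eps_1$ so small that $|\ell_\eps-1|<\frac1{10}$ for complex $\eps$, and that $g_\eps$ has negative curvature for real $\eps$.

\subsection{The exponents}
For real $\eps>0$, the hypersurface $Y$ is still totally geodesic and hyperbolic. The linearized transverse equation along it is $\ddot r=\ell^2r$, with $\ell=\ell_\eps>1$. An invariant measure with $a(\mu)=0$ is carried by $S^*Y$. It therefore has
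\[\chi(\mu)=\ell,\qquad\varphi(\mu)=d-2+\ell,\qquad h_{KS}(\mu)\le d-2,\]
with equality for the Liouville measure of $Y$.

If $q(\mu_n)\ge\alpha$, with $q=-na$, then every limit point of $(\mu_n)$ is such a measure. Semicontinuity gives the bound on $H(\alpha)$ in (ii). Since $q(\mu_n)\le0$, it also gives $\limsup\cH(\alpha)\le d-2-(1+2\alpha/\ell)_+$. Testing with the Liouville measure of $Y$ gives the reverse inequality. This proves (ii).

\subsection{Complex metrics}
Fix $n$ and $\alpha\in\,]-1,-\frac12[$, and put $R=1-\alpha<2$. Fix a smooth density on $M$, equal to $dr\,d\mathrm{vol}_Y$ in the collar. After conjugation by the square root of the ratio of densities, $\h^{-1}(P-\frac12)+iq$ becomes the operator $\cA_\eps$ defined by
\[\langle\cA_\eps u,v\rangle=\frac\h2\int g_\eps^{-1}(du,d\bar v)+\int\Big(-\frac1{2\h}+iq+\h W_\eps\Big)u\bar v .\]
Here $W_\eps$ is a smooth function, bounded and holomorphic in $\eps$. So $\cA_\eps$ makes sense for complex $\eps$. When $s=-\Im\eps\ge0$, the sign of $q$ gives
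\begin{equation}\label{e:im}
\Im\langle\cA_\eps u,u\rangle\le-\frac{s\h}2\int\mathsf k(du,d\bar u)+C\h\|u\|^2 .
\end{equation}
In particular $\|(\cA_\eps-i)^{-1}\|\le2$ for small $\h$. For $s\ge0$, set
\[F_\h(\eps)=\sum_{\zeta\in Sp(\cA_\eps)}\log^+\frac R{|\zeta-i|}.\]
For real $\eps$ we have $F_\h(\eps)\le N(\alpha)\log4$.

The function $F_\h$ is the maximum, over $j\ge0$, of the logarithm of the spectral radius of the $j$-th exterior power of the compact operator $R(\cA_\eps-i)^{-1}$. Locally, only finitely many $j$ matter. So $F_\h$ is continuous, and it is subharmonic by Vesentini's theorem: the logarithm of the spectral radius of a holomorphic family is subharmonic \cite{Ve68}.

Write $P_Y=-\h^2\Delta_Y$ and $\cN=(P_Y-1)/2\h$. Let $\psi(r)$ be a cutoff supported in the collar and equal to $1$ near $Y$.

\begin{lem}\label{l:coer}
Let $\h\le s$, $\|u\|=1$, $|\zeta|\le4$ and $\|(\cA_\eps-\zeta)u\|\le2$. Put $v=\psi u$. Then
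\[\|u-v\|^2+\big\langle(\h^2D_r^2+r^2+|P_Y-1|)v,v\big\rangle\le C\h/s .\]
Moreover, $F_\h(\eps)\le Cs^{-2}\h^{2-d}$ for all $s>0$ and small $\h$. The constants do not depend on $\eps$.
\end{lem}
\begin{proof}
By \eqref{e:im}, $\h^2\int\mathsf k(du,d\bar u)\le C\h/s$. Let $\varrho$ equal $|r|$ in the collar and $r_0$ outside it, so that $\varrho^2|du|^2\le C\mathsf k(du,d\bar u)$. Pairing $\h(\cA_\eps-\zeta)u$ with $\varrho^2u$ gives
\[\|\varrho u\|^2\le C\h^2\|\varrho\,du\|^2+C\h\le C\h/s .\]
This bounds every term except the one with $P_Y$. It also follows that $\|(\cA_\eps-\zeta)v\|\le C$. In the collar,
\[2\h\cA_\eps=(1+2\eps)\h^2D_r^2+(P_Y-1)+(\cosh^{-2}r-1+\eps r^2)P_Y+O(\h),\]
where the last term is a multiplication operator. Pair this, applied to $v$, with $\operatorname{sign}(P_Y-1)v$. We get
\[\langle|P_Y-1|v,v\rangle\le C\|\h D_rv\|^2+C\langle r^2P_Yv,v\rangle+C\h\le C\h/s .\]

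By Weyl's inequality, $F_\h(\eps)$ is at most $\log4$ times the number of singular values of $(\cA_\eps-i)^{-1}$ that exceed $1/R$. This number is the dimension of a space on which $\|(\cA_\eps-i)u\|\le R\|u\|$.

Suppose $\h/s$ is small. On this space $\|v\|\ge\|u\|/2$. By the min-max principle, its dimension is at most the number of eigenvalues below $C\h/s$ of $\h^2D_r^2+r^2+|P_Y-1|$ on $\R\times Y$. The oscillator has $O(s^{-1})$ such levels. By Weyl's law with remainder on $Y$, the operator $|P_Y-1|$ has $O(s^{-1}\h^{2-d})$.

If $\h/s$ is not small, the real part of the form gives $\|\h\,du\|\le C\|u\|$. The dimension is then $O(\h^{-d})=O(s^{-2}\h^{2-d})$.
\end{proof}

\begin{lem}\label{l:limit}
There is $c_Y>0$ such that, for each fixed $\eps$ with $s>0$,
\[\lim_{\h\to0}\h^{d-2}F_\h(\eps)=F_0(\eps):=c_Y\int_\R\log^+\frac R{|x-i\ell_\eps/2-i|}\,dx .\]
\end{lem}
\begin{proof}
Constants may now depend on $\eps$, and $\zeta$ ranges over the disc $\mathcal D=\{|\zeta-i|<2.1\}$.

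\emph{The model.} On $\R\times Y$, let $\cA^0=\mathcal O+\cN$, where
\[\mathcal O=\frac1{2\h}\big((1+2\eps)\h^2D_r^2-(1-\eps)r^2\big).\]
After the scaling $r=\sqrt\h\,x$, this is a fixed elliptic complex harmonic oscillator. Its spectrum consists of the simple eigenvalues $-i(j+\frac12)\ell_\eps$, $j\ge0$ \cite{Sj74}. The first eigenfunction is a Gaussian $e(r)$ of width $\sqrt\h$. If $\int e^2=1$, the corresponding spectral projector is $v\mapsto(\int ve)\,e$.

Only the first eigenvalue lies in the strip $-1.1\le\Im w\le3.1$. In that strip, $\|(\mathcal O-w)v\|\ge\|v\|$ for large $|\Re w|$. Indeed, if this fails, the imaginary part of the form bounds $\|D_xv\|+\|xv\|$ by $C\|v\|$, and the real part then bounds $|\Re w|$.

Let $\phi_j$ be orthonormal eigenfunctions of $\cN$, with eigenvalues $\nu_j$. Keep only the indices with $|\nu_j|\le4$; there are $O(\h^{2-d})$ of them. Decomposing into modes on $Y$, we obtain
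\begin{equation}\label{e:model}
\|v\|\le C\|(\cA^0-\zeta)v\|+C\big\|\big(\textstyle\int v\,e\,\bar\phi_j\big)_{|\nu_j|\le4}\big\| .
\end{equation}

\emph{Comparison with $\cA_\eps$.} In the collar, $q=O(r^2)$ and
\begin{equation}\label{e:diff}
\cA_\eps-\cA^0=\frac{\cosh^{-2}r-1+r^2}{2\h}P_Y-(1-\eps)r^2\cN+iq+\h W_\eps .
\end{equation}
Multiply $e$ by a factor $1+O(\h^\infty)$ so that $\int\psi^2e^2=1$. Put
\[R_-(c_j)=\psi e\sum_jc_j\phi_j,\qquad R_+u=\Big(\int\psi u\,e\,\bar\phi_j\Big)_j,\qquad D=\operatorname{diag}(\nu_j-i\ell_\eps/2).\]
Then $R_\pm=O(1)$ and $R_+R_-=1$. By \eqref{e:diff}, $\cA_\eps R_-=R_-D+O(\h)$ and $R_+\cA_\eps=DR_++O(\h)$. We claim that, for small $\h$,
\begin{equation}\label{e:apriori}
\|u\|\le C\|(\cA_\eps-\zeta)u\|+C\|R_+u\| .
\end{equation}
Otherwise, along a sequence $\h\to0$, there are unit vectors $u$ for which both norms on the right are $o(1)$. Put
\[v=\mathbf 1(|\cN|\le\h^{-1/3})\,\psi(\h^{-1/3}r)\,u .\]
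By Lemma \ref{l:coer}, $u-v=o(1)$ and $[\cA_\eps,\psi(\h^{-1/3}r)]u=O(\h^{1/6})$. The function $iq+\h W_\eps$ is $O(\h^{2/3})$ on the support of this cutoff, and the rest of $\cA_\eps$ commutes with $\cN$ there. The first two terms of \eqref{e:diff}, applied to $v$, are $O(\h^{1/3})$. So $(\cA^0-\zeta)v=o(1)$, which contradicts \eqref{e:model}.

\emph{Counting.} Decompose $L^2=\operatorname{Ran}R_-\oplus\ker R_+$. The off-diagonal blocks of $\cA_\eps-\zeta$ are $O(\h)$. The block on $\ker R_+$ is Fredholm of index zero, and it has an $O(1)$ inverse by \eqref{e:apriori}. Taking the Schur complement, the eigenvalues of $\cA_\eps$ in $\mathcal D$ are the zeros of $\det(D-\zeta+E(\zeta))$, where $E$ is holomorphic and $\|E\|=O(\h)$.

The hyperbolic manifold $Y$ has dimension $d-1\ge2$, and its Weyl law holds with remainder $o(\h^{2-d})$ \cite{DG75}. So $\h^{d-2}\sum_j\delta_{\nu_j}$ tends to $c_Y\,dx$ on $[-4,4]$, for some $c_Y>0$. The subharmonic functions $\h^{d-2}\log|\det(D-\zeta+E(\zeta))|$ are uniformly bounded above. Away from the line $\Im\zeta=-\Re\ell_\eps/2$, they converge locally uniformly to
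\[c_Y\int_{-4}^4\log|x-i\ell_\eps/2-\zeta|\,dx .\]
A family of subharmonic functions which is bounded above, and bounded below at one point, is relatively compact in $L^1_{loc}$ \cite[Thm 4.1.9]{Ho83}. So the convergence holds in $L^1_{loc}(\mathcal D)$, and the Laplacians converge weakly as measures. Since there is no eigenvalue in $|\zeta-i|<\frac12$, the lemma follows.
\end{proof}

\subsection{Back to real metrics}
The function $F_0$ is continuous up to the real axis. It is positive on the open set $\mathcal U=\{\eps\in\,]0,\eps_1[,\ \ell_\eps<-2\alpha\}$.

Let $[b_1,b_2]\subset\mathcal U$ have midpoint $b$. Consider the triangle in the lower half-plane with this base and with base angles $\pi/4$. The function
\[\omega(\eps)=\Im\big((\eps-b_1)^{-2}-(\eps-b_2)^{-2}\big)\]
is harmonic and nonnegative in the triangle. It vanishes on $]b_1,b_2[$, and it is at least $1/(2s^2)$ on the two slanted sides. By Lemma \ref{l:coer} and the maximum principle,
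\[\h^{d-2}F_\h(b-is)\le\max_{[b_1,b_2]}\h^{d-2}F_\h+C\omega(b-is).\]
Let $\h\to0$, using Lemma \ref{l:limit}, and then let $s\to0$. We obtain
\[\liminf_{\h\to0}\ \max_{[b_1,b_2]}\h^{d-2}F_\h\ge F_0(b).\]
Consequently, for each $j\ge1$, the open set
\[\{\eps\in\mathcal U,\ \h^{d-2}F_\h(\eps)>F_0(\eps)/2\ \text{ for some }\h<1/j\}\]
is dense in $\mathcal U$. By Baire's theorem, $\limsup\h^{d-2}N(\alpha)>0$ for all $\eps\in\mathcal U$ outside a meagre set. Remove these meagre sets for all $n$ and all rational $\alpha\in\,]-1,-\frac12[$. Since $N(\alpha)$ is nonincreasing in $\alpha$, this proves (i) and completes the proof of Theorem \ref{t:lower}. \qed

\section{Symbol classes}\label{s:symbols}
For $0\le\delta<\frac12$, the class $\PDO^m_\delta$ consists of the quantizations of symbols satisfying
\[|\partial_x^\nu\partial_\xi^{\nu'}b|\le C_{\nu,\nu'}\h^{-\delta(|\nu|+|\nu'|)}\langle\xi\rangle^{m-|\nu'|},\]
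plus $O(\h^\infty)$ smoothing operators. We omit the index $\delta=0$. Operators in $\PDO^0_\delta$ are uniformly bounded on $L^2$. They form an algebra, and their commutators lie in $\h^{1-2\delta}\PDO^0_\delta$ \cite{Zw12}.

We used Egorov's theorem in the following form \cite{BR02}, \cite[\S11.4]{Zw12}. Let $\tilde P\in\PDO^0$ be self-adjoint, and equal to a constant plus a compactly microlocalized operator. Suppose that its Hamiltonian flow satisfies $\|d\Phi^t\|\le Ce^{\lambda_1|t|}$ with $\lambda_1<1$, and let $\lambda_1/2<\delta<\frac12$. If $R$ is bounded in $\PDO^0$, then $e^{it\tilde P/\h}Re^{-it\tilde P/\h}$ is bounded in $\PDO^0_\delta$, uniformly for $|t|\le\frac12|\log\h|$.

\end{document}
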